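# Optimal uniform convergence rates of monotone schemes for uniformly convex Hamilton–Jacobi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crandall and Lions proved in 1984 that monotone schemes for Hamilton–Jacobi equations converge uniformly at rate $h^{1/2}$. We determine the optimal rate when the Hamiltonian is locally uniformly convex in the momentum. For Lipschitz data, every consistent monotone scheme converges at rate $h\log(1/h)$ if the Hamiltonian is $C^{1,1}$ in space, and at rate $h^{2/3}$ if it is only Lipschitz in space. The same rates hold for the fast marching method with variable speed and an arbitrary closed source set. All the rates are sharp. The proof builds a barrier from a discrete minimum action and its discrete Euler–Lagrange equation.

## 1. Introduction

We consider the Cauchy problem
$$u_t+H(x,D_xu)=0\ \text{ in }(0,\infty)\times\mathbb R^d,\qquad u(0,\cdot)=g,\tag{1}$$
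and the static problem
$$H(x,Du)=0\ \text{ in }\mathbb R^d\setminus\Gamma,\qquad u=0\ \text{ on }\Gamma .\tag{2}$$

**Previous results.** For (1), the general sup-norm error bound for monotone schemes is $O(h^{1/2})$, due to Crandall–Lions [8] and Souganidis [18]. It is sharp for linear transport. For convex $H$, first order is known in $L^1$ for semiconcave data and schemes that preserve semiconcavity (Lin–Tadmor [12], Basti–Camilli [3]). The resulting $L^p$ rate in [3] is $h^{1/2+1/(2p)}$, which is again $h^{1/2}$ for $p=\infty$. First order is also known when only time is discretized [5].

For (2), the general bound is likewise $O(h^{1/2})$ (Deckelnick–Elliott [9], Mirebeau [13]), although computations show nearly first order. Zhao [19] obtained $O(h\log(1/h))$ for constant speed and a point source. Akian and Liu [1] obtain first order for particular semi-Lagrangian schemes, under additional regularity assumptions on the dynamics and on the boundary of the target.

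Chaintron–Daudin [6] and Cirant–Goffi [7] recently showed that uniform convexity improves the *vanishing viscosity* rate from $\sqrt\varepsilon$ to $\varepsilon\log(1/\varepsilon)$; see also [14]. Both papers raise the corresponding question for numerical schemes.

**What is new.** We answer that question for first-order equations, with matching upper and lower bounds. The estimates hold at every node, including on shocks and caustics. The mesh may be unstructured. The numerical Hamiltonian need not be smooth or convex, the numerical viscosity may degenerate, and the scheme need not preserve semiconcavity.

**Method.** We start from an idea of Jin [10], used there for the Freidlin–Wentzell minimum action. A bound on a discrete action with time step $\varepsilon$ only gives steps of length $O(\varepsilon^{1/2})$. The discrete Euler–Lagrange equation bounds the momentum of a minimizer independently of the mesh, so its steps have length $O(\varepsilon)$. This upgrades half-order consistency to first order.

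We apply this to a discrete action with a smoothing inserted after each step. We then use the Euler–Lagrange equation a second time, as a change of variables whose Jacobian pays for the smoothing. That part is a discrete relative of the $L^1$ and entropy arguments in [12, 6, 7]. The outcome is a smooth approximate subsolution whose defect absorbs its own Hessian (Theorem 6). It therefore absorbs the truncation error of every monotone scheme.

## 2. Results

Fix $\alpha\in[0,1]$ and put
$$\beta=\frac{2(1+\alpha)}{3+\alpha}\in[2/3,\,1].$$
Balls are closed, and matrices carry the operator norm.

**Hypothesis $(H_\alpha)$.** $H(x,p)\to\infty$ as $|p|\to\infty$, uniformly in $x$. For each $R$ there are $\theta_R,M_R>0$ such that, on $\mathbb R^d\times B_R$:

- $H$ and $D_pH$ are bounded and Lipschitz;
- $p\mapsto H(x,p)-\theta_R|p|^2/2$ is convex;
- $|H(x+a,p)+H(x-a,p)-2H(x,p)|\le M_R|a|^{1+\alpha}$ for all $a$.

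For $\alpha=0$ the last condition follows from the first, and $\beta=2/3$. Hamiltonians that are $C^{1,1}$ in $x$ have $\alpha=\beta=1$.

**Definition.** Let $G\subset\mathbb R^m$ be closed, let $G^\circ\subset G$, and let $U:G\to\mathbb R$ be continuous (which is automatic on a grid). Write $[\varphi]_X=\sup_{B_h(X)}|D^2\varphi|$. We call $U$ an *$(h,A,R)$-solution* of $\mathbf H(X,DU)=0$ on $G^\circ$ if the following holds. For every $X\in G^\circ$ and every $\varphi\in C^2(B_h(X))$ with $|D\varphi|\le R$,
$$\pm\,\mathbf H(X,D\varphi(X))\le Ah\,(1+[\varphi]_X)\tag{3}$$
whenever $\pm(U-\varphi)$ attains its maximum over $G\cap B_h(X)$ at $X$.

For (1) we take $X=(t,x)$ and $\mathbf H(X,(q,p))=q+H(x,p)$.

Every monotone consistent scheme has this property. Indeed, write the scheme at $X$ as
$$F_X[U]=F_X\big((U(X)-U(Y))_{Y\in G\cap B_h(X)}\big)=0 .$$
Monotonicity means that $F_X$ is nondecreasing in each argument. Consistency means that $|F_X[\varphi]-\mathbf H(X,D\varphi(X))|\le Ah(1+[\varphi]_X)$ when $|D\varphi|\le R$. At a maximum of $U-\varphi$ we get $F_X[\varphi]\le F_X[U]=0$, which gives (3). Minima are symmetric.

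This covers the explicit and implicit Lax–Friedrichs, Godunov and upwind schemes. As usual, a CFL condition is needed only on a bounded range of slopes, containing $[-R,R]$ and the slopes of $U$.

**Theorem 1.** Assume $(H_\alpha)$, let $g$ be Lipschitz, and let $u$ be the viscosity solution of (1). There is $R=R(H,\operatorname{Lip}g)$ such that for every $A$ there are $C,h_0>0$, depending only on $H$, $\operatorname{Lip}g$ and $A$, with the following property.

Let $h\le h_0$ and $G\subset[0,T]\times\mathbb R^d$. Let $U$ be an $(h,A,R)$-solution of (1) on a set $G^\circ\supset G\cap\{t>h\}$, with $U-u$ bounded. Put $E_0=\sup_{G\setminus G^\circ}|U-u|$. Then
$$|U-u|(t,x)\le E_0+Ch\log(1/h)+C\,t\,h^\beta\qquad\text{on }G .$$

For a one-step scheme started from $g$ we have $E_0=0$.

For (2), assume that $\Gamma$ is closed and nonempty and that $\sup_xH(x,0)<0$. The solution $u$ is the largest Lipschitz function that vanishes on $\Gamma$ and satisfies $H(x,Du)\le0$ a.e. in $\mathbb R^d$. It is a viscosity solution outside $\Gamma$ by Perron's method [2], and it is comparable to $d_\Gamma=\operatorname{dist}(\cdot,\Gamma)$.

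**Theorem 2.** Assume $(H_\alpha)$ and $\sup_xH(x,0)<0$. For every $A_0$ there is $R=R(H,A_0)$ such that for every $A$ there are $C,h_0>0$, depending only on $H,A_0,A$, with the following property.

Let $h\le h_0$. Let $U$ be an $(h,A,R)$-solution of (2) on a set $G^\circ\supset G\cap\{d_\Gamma>A_0h\}$, with $0\le U\le A_0(h+d_\Gamma)$. Then
$$|U-u|\le Ch\log(1/h)+C\,d_\Gamma\,h^\beta\qquad\text{on }G .$$

The fast marching method [16] for $|Du|=f$ computes the nonnegative solution of the Rouy–Tourin scheme [15] on $h\mathbb Z^d$:
$$\sum_{i=1}^d(D_i^hU)^2=f^2\ \text{ off }\Gamma_h,\qquad U=0\ \text{ on }\Gamma_h,\tag{4}$$
where $D_i^hU(x)=h^{-1}\max\{0,\ U(x)-U(x+he_i),\ U(x)-U(x-he_i)\}$. We take $\Gamma_h\subset h\mathbb Z^d$ within Hausdorff distance $\sqrt d\,h$ of $\Gamma$.

**Corollary 3.** Let $f$ be bounded and Lipschitz with $\inf f>0$. On sets where $d_\Gamma$ is bounded, the error of (4) is $O(h^{2/3})$. If $Df$ is also Lipschitz, the error is $O(h\log(1/h))$.

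*Proof.* The scheme is monotone and consistent with $H=|p|^2-f^2$. For neighbouring nodes $x,y$ we have $U(x)\le U(y)+h\sup f$, so $U\le A_0(h+d_\Gamma)$. Apply Theorem 2. ∎

The next corollary improves the $O(h^{1/2})$ bound for discrete effective Hamiltonians (see Soga [17]).

**Corollary 4.** Let $H$ satisfy $(H_\alpha)$ and be periodic in $x$, with effective Hamiltonian $\overline H$. Suppose that a monotone consistent time-stepping scheme has a solution $P\cdot x+v_h(x)-\lambda_ht$ with $v_h$ bounded. Then $|\lambda_h-\overline H(P)|\le Ch^\beta$. For $\alpha=1$ this is first order, with no logarithm.

*Proof.* Apply Theorem 1 with $u=P\cdot x+v(x)-\overline H(P)t$, where $v$ is a periodic corrector. Divide by $t$ and let $t\to\infty$. ∎

**Theorem 5.** Both error terms in Theorems 1 and 2 are sharp, for the Lax–Friedrichs scheme and for (4) respectively. The term $h\log(1/h)$ is needed even for smooth $H$ and, in (1), smooth $g$. For each $\alpha\in[0,1]$, the terms $t\,h^\beta$ and $d_\Gamma h^\beta$ are needed.

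The explicit lower bounds are (18)–(21) in Section 6.

## 3. The barrier

Let $K,\Lambda\ge1$. In this section and the next, $H$ is a smooth function on $\mathbb R^m\times B_{K+3}$ satisfying
$$|H|+|DH|+|H_{pp}|+|H_{xp}|\le M,\qquad H_{pp}\ge\theta I,\qquad |H_{xx}|\le M\Lambda^2 .\tag{5}$$
Constants $c,C>0$ depend only on $m,K,M,\theta$. In particular, they do not depend on $\Lambda$.

**Theorem 6.** Let $u$ be $K$-Lipschitz on $\mathbb R^m$ with $H(x,Du)\le0$ a.e., and let $0<\varepsilon\le c/\Lambda$. There is $W\in C^2(\mathbb R^m)$ such that
$$|DW|\le K+1,\qquad u-C\varepsilon\log(1/\varepsilon)\le W\le u,$$
and
$$H(x,DW(x))+c\,\varepsilon\sup_{B_\varepsilon(x)}|D^2W|\le C\varepsilon\Lambda\qquad\text{for all }x.\tag{6}$$

### Step 0. Normalization

Choose a smooth cutoff $\chi(p)$ equal to $1$ on $B_{K+1}$ and supported in $B_{K+2}$. Choose a smooth convex $\psi\ge0$ with bounded Hessian, vanishing on $B_K$, and with $\psi\ge1$ and $D^2\psi\ge I$ for $|p|\ge K+1$. A suitable convex function of $|p|^2$ will do.

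Replace $H$ by $\chi H+C\psi$ with $C$ large. The new Hamiltonian equals the old one on $B_K$, dominates it on $B_{K+1}$, and is at least $1$ for $|p|\ge K+1$. It suffices to find $W$ for the new Hamiltonian. Indeed, (6) then forces $|DW|\le K+1$ when $\varepsilon\Lambda$ is small, and so implies (6) for the old one.

After enlarging $M$, we have on all of $\mathbb R^m\times\mathbb R^m$
$$\theta I\le H_{pp}\le MI,\quad |H_x|+|H_{xp}|\le M,\quad |H_{xx}|\le M\Lambda^2,\quad H_x=0\ \text{ for }|p|\ge K+2 .$$
Let $L(x,v)=\sup_p(p\cdot v-H(x,p))$. At $p=L_v(x,v)$,
$$L_x=-H_x,\quad L_{vv}=H_{pp}^{-1},\quad L_{vx}=-H_{pp}^{-1}H_{px},\quad L_{xx}=-H_{xx}+H_{xp}H_{pp}^{-1}H_{px}.$$
Hence
$$|L_x|\le M,\qquad D^2L[(a,b),(a,b)]\le C_0(\Lambda^2|a|^2+|b|^2).\tag{7}$$
Mollifying $u$ and using the inequalities of Jensen and Fenchel gives the standard bound
$$u(\gamma(s))-u(\gamma(0))\le\int_0^sL(\gamma,\dot\gamma)\tag{8}$$
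for every absolutely continuous curve $\gamma$.

We use two operators:
$$\mathcal Tw(x)=\min_v\{w(x-\varepsilon v)+\varepsilon L(x,v)\},\qquad J=(I-\varepsilon^2\Delta)^{-1}.$$
The first is one step of the discrete minimum action. The second is convolution, at scale $\varepsilon$, with the probability density
$$\int_0^\infty e^{-s}(4\pi s)^{-m/2}e^{-|x|^2/4s}\,ds .$$
This density lies in $W^{1,1}$ and has a finite first moment. So for Lipschitz $z$ we have $Jz\in C^2$, $|Jz-z|\le C\varepsilon\operatorname{Lip}z$ and $|D^2Jz|\le C\varepsilon^{-1}\operatorname{Lip}z$. Moreover, $J$ does not increase Lipschitz or semiconcavity constants.

Let $w_0=Ju$ and $z_0=u$, and define
$$z_{n+1}=\mathcal Tw_n,\qquad w_{n+1}=Jz_{n+1}.$$
Then, for all $n\ge0$,
$$z_n=w_n-\varepsilon^2\Delta w_n .\tag{9}$$

### Step 1. The discrete Euler–Lagrange equation

Suppose that $|Dw_n|\le K+3$, as holds for $n=0$. Let $v$ be a minimizer for $\mathcal Tw_n(x)$, and put $y=x-\varepsilon v$ and $p=Dw_n(y)$. Stationarity gives $p=L_v(x,v)$, that is,
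$$x=y+\varepsilon H_p(x,Dw_n(y)).\tag{10}$$

The function $z_{n+1}$ is an infimum of uniformly Lipschitz functions. It is touched from above at $x$ by $w_n(\cdot-\varepsilon v)+\varepsilon L(\cdot,v)$. So wherever it is differentiable,
$$Dz_{n+1}(x)=p-\varepsilon H_x(x,p).$$
The momentum therefore does not change if $|p|\ge K+2$, and changes by at most $\varepsilon M\le1$ otherwise. Thus $z_{n+1}$ and $w_{n+1}$ are $(K+3)$-Lipschitz.

By induction and (10), we have, uniformly in $n$ and $\varepsilon$ and for every minimizer $v$,
$$|Dw_n|\le K+3,\quad |v|\le C,\quad \varepsilon|D^2w_n|\le C,\quad |w_n-z_n|+|w_{n+1}-w_n|\le C\varepsilon .\tag{11}$$

Apply (8) to the segment from $y$ to $x$, traversed in time $\varepsilon$. By (7) and the velocity bound, its action is at most $\varepsilon L(x,v)+C\varepsilon^2$. Hence
$$u(x)-z_{n+1}(x)\le u(y)-w_n(y)+C\varepsilon^2 .\tag{12}$$

### Step 2. Semiconcavity

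Put
$$N=\lceil1/(\varepsilon\Lambda)\rceil,\qquad \nu_n=\min(n+1,N),\qquad b_n=\frac{B}{\varepsilon\nu_n},$$
where the constant $B\ge\max(2,5C_0)$ is so large that $D^2w_0\le b_0I$. Since $N\le2/(\varepsilon\Lambda)$, the sequence $b_n$ is nonincreasing and satisfies
$$1\le b_n\le B/\varepsilon,\qquad \varepsilon\sum_{j<n}b_j\le C\big(\log(1/\varepsilon)+n\varepsilon\Lambda\big).\tag{13}$$

We claim that $D^2w_n\le b_nI$ for all $n$. Assume this for $n$, and put $\nu=\nu_{n+1}$. With $x,y,v$ as above, use the velocities $v\pm a/(\varepsilon\nu)$ at the points $x\pm a$. Their starting points are $y\pm(1-1/\nu)a$. By (7),
$$\frac{z_{n+1}(x+a)+z_{n+1}(x-a)-2z_{n+1}(x)}{|a|^2}\le\Big(1-\frac1\nu\Big)^2b_n+C_0\Big(\varepsilon\Lambda^2+\frac1{\varepsilon\nu^2}\Big).$$
We have $\nu_n\ge\nu-1$ and $\Lambda\le2/(\varepsilon\nu)$. The right side is thus at most $(B(\nu-1)+5C_0)/(\varepsilon\nu^2)\le b_{n+1}$. Applying $J$ proves the claim.

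### Step 3. The Jacobian pays for the smoothing

We show that
$$w_n\ge u-C\varepsilon\log(1/\varepsilon)-Cn\varepsilon^2\Lambda .\tag{14}$$
Fix $x_0$ and define
$$I_n=\int_{\mathbb R^m}\exp\Big(\frac\theta\varepsilon(u-z_n)(x)-|x-x_0|\Big)\,dx .$$
Since $z_0=u$, we have $I_0\le C$.

We may assume $\varepsilon M\le1/2$. Then (10) has a unique solution $x=X(y)$ for every $y$, by contraction. The map $X$ is $C^1$, with
$$DX=(I-\varepsilon H_{px})^{-1}(I+\varepsilon H_{pp}D^2w_n).$$
Let $E$ be the closed set of those $y$ for which $(X(y)-y)/\varepsilon$ is a minimizer for $\mathcal Tw_n(X(y))$. Every $x$ has a minimizer, so $X(E)=\mathbb R^m$.

On $E$, the second-order condition for a minimum reads $\varepsilon D^2w_n+H_{pp}^{-1}\ge0$. Hence $I+\varepsilon H_{pp}D^2w_n$ is similar to a positive semidefinite matrix. Its determinant therefore lies between $0$ and $\exp(\varepsilon\operatorname{tr}(H_{pp}D^2w_n))$. Since $D^2w_n-b_nI\le0$ and $H_{pp}\ge\theta I$,
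$$\operatorname{tr}(H_{pp}D^2w_n)\le\theta(\Delta w_n-mb_n)+mMb_n .$$
It follows that
$$|\det DX|\le\exp(\theta\varepsilon\Delta w_n+C\varepsilon b_n)\qquad\text{on }E .$$

Now use the area formula, (12), and $|X(y)-y|\le C\varepsilon$:
$$I_{n+1}\le e^{C\varepsilon b_n}\int_E\exp\Big(\frac\theta\varepsilon\big(u-w_n+\varepsilon^2\Delta w_n\big)(y)-|y-x_0|\Big)dy\le e^{C\varepsilon b_n}I_n .$$
The last inequality uses (9). By (13),
$$\log I_n\le C\big(\log(1/\varepsilon)+n\varepsilon\Lambda\big).$$
On the other hand, integrating only over $B_\varepsilon(x_0)$ and using (11) gives
$$I_n\ge c\,\varepsilon^m\exp\big(\theta(u-w_n)(x_0)/\varepsilon\big).$$
These two bounds prove (14).

### Step 4. The smoothing yields the Hessian

Use the bounded velocity $v=H_p(x,Dw_n(x))$ as a competitor in $\mathcal Tw_n(x)$. Semiconcavity gives
$$z_{n+1}\le w_n-\varepsilon H(x,Dw_n)+C\varepsilon^2b_n .$$
A symmetric matrix $Q\le bI$, with $b\ge0$, satisfies $\operatorname{tr}Q\le-|Q|+(m+1)b$. So (9) gives
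$$\frac{w_{n+1}-w_n}\varepsilon+H(x,Dw_n)+\varepsilon|D^2w_{n+1}|\le C_1\varepsilon b_n .$$

Set $\tilde w_n=w_n-C_1\varepsilon^2\sum_{j<n}b_j+C_2n\varepsilon^2\Lambda$. By (13) and (14), we can fix $C_2$ so that
$$\tilde w_n\ge u-C\varepsilon\log(1/\varepsilon)+n\varepsilon^2\Lambda .\tag{15}$$
We also have $|\tilde w_{n+1}-\tilde w_n|\le C\varepsilon$ and
$$\frac{\tilde w_{n+1}-\tilde w_n}\varepsilon+H(x,Dw_n)+\varepsilon|D^2w_{n+1}|\le C_2\varepsilon\Lambda .\tag{16}$$

### Step 5. A soft minimum over $n$

Define
$$S=-\varepsilon\log\sum_{n\ge0}e^{-\tilde w_n/\varepsilon},\qquad \pi_n=e^{(S-\tilde w_n)/\varepsilon},$$
so that $\sum\pi_n=1$. By (11) and (15), the series converges locally in $C^2$. Since $\sum e^{-n\varepsilon\Lambda}\le2/\varepsilon$,
$$u-C\varepsilon\log(1/\varepsilon)\le S\le w_0\le u+C\varepsilon .$$
Differentiating gives
$$DS=\sum\pi_nDw_n,\qquad D^2S=\sum\pi_nD^2w_n-\frac1\varepsilon\sum\pi_n(Dw_n-DS)^{\otimes2}.$$
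With $\sigma^2=\sum\pi_n|Dw_n-DS|^2$, it follows that
$$\varepsilon|D^2S|\le C\pi_0+\varepsilon\sum_{n\ge1}\pi_n|D^2w_n|+\sigma^2 .$$

Multiply (16) by $\pi_n$ and sum over $n$. The three terms on the left are bounded below as follows.

- Since $s\ge1-e^{-s}$, we have $\pi_n(\tilde w_{n+1}-\tilde w_n)/\varepsilon\ge\pi_n-\pi_{n+1}$. These differences sum to $\pi_0$.
- Uniform convexity gives $\sum\pi_nH(x,Dw_n)\ge H(x,DS)+\theta\sigma^2/2$.
- Since $\pi_n\ge c\,\pi_{n+1}$, the third term contributes at least $c\,\varepsilon\sum_{n\ge1}\pi_n|D^2w_n|$.

Therefore
$$H(x,DS)+c\,\varepsilon|D^2S|\le C_2\varepsilon\Lambda .$$

### Step 6. From a point to a ball

Let $\rho_\varepsilon$ be the probability density proportional to $e^{-|x|/\varepsilon}$. Put $W=\rho_\varepsilon*S-C\varepsilon$, with $C$ so large that $W\le u$. The lower bound on $W$ follows from that on $S$.

If $|x'-x|\le\varepsilon$, then $\rho_\varepsilon(x'-\cdot)\le e\,\rho_\varepsilon(x-\cdot)$. Hence
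$$\sup_{B_\varepsilon(x)}|D^2W|\le e\,(\rho_\varepsilon*|D^2S|)(x).$$
Jensen's inequality and $|H_x|\le M$ give
$$H(x,DW(x))\le\big(\rho_\varepsilon*H(\cdot,DS)\big)(x)+C\varepsilon .$$
Together with Step 5, these prove (6). ∎

## 4. Semiconcavity of solutions

The following estimate is classical [4]. We prove it in order to track the dependence on $\Lambda$.

**Lemma 7.** Let $H$ and $u$ be as in Theorem 6, and suppose that $u$ is a viscosity solution of $H(x,Du)=0$ in an open set $\Omega$. Let $x\in\Omega$ and $r=\operatorname{dist}(x,\Omega^c)$. There is $p\in B_K$ with $H(x,p)=0$ and
$$u(x+a)\le u(x)+p\cdot a+C(\Lambda+1/r)|a|^2\qquad\text{for all }a .$$

*Proof.* Normalize $H$ as in Step 0. The viscosity solution of $v_s+H(x,Dv)=0$ with $v(0,\cdot)=u$ is given by the Lax–Oleinik formula [4]:
$$v(s,x)=\min_{\gamma(s)=x}\Big\{u(\gamma(0))+\int_0^sL(\gamma,\dot\gamma)\Big\}.$$
By (7), it is $(K+M)$-Lipschitz in $x$ for $s\le1$. The function $u$ is a stationary solution of the same equation in $\Omega$. Finite speed of propagation [2] gives $v(s,x)=u(x)$ for $s=\min(cr,1/\Lambda)$.

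Take a minimizer $\gamma$ for this $s$, and apply (8) to the curve $\tau\mapsto\gamma(\tau)+\tau a/s$. By (7),
$$u(x+a)\le u(x)+p\cdot a+C(s\Lambda^2+1/s)|a|^2,\qquad p=\frac1s\int_0^s(\tau L_x+L_v)\,d\tau .$$
If $u$ is differentiable at $x$, then $p=Du(x)$, so $|p|\le K$ and $H(x,p)=0$. For general $x$, take a limit along points of differentiability. ∎

## 5. Proofs of Theorems 1 and 2

### Reduction to smooth Hamiltonians

Put $\delta=h^{2/(3+\alpha)}$ and $\Lambda=\delta^{(\alpha-1)/2}$. Then
$$h\Lambda=\delta^{1+\alpha}=h^\beta .$$
Let $H^\delta$ be the mollification of $H$ in $x$ and in $p$, with even compactly supported kernels at scale $\delta$. On bounded sets of $p$, hypothesis $(H_\alpha)$ gives
$$|H^\delta-H|\le C\delta^{1+\alpha},\qquad |H^\delta_{xx}|\le C\delta^{\alpha-1}.$$
For the second bound, note that the Hessian of the kernel is even and has integral zero. The remaining bounds in (5), and coercivity, hold uniformly in $\delta$.

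Let $u^\delta$ solve (1) or (2) with $H^\delta$. By coercivity, its Lipschitz constant in all variables is bounded independently of $\delta$.

- For (1), comparison gives $|u^\delta-u|\le Cth^\beta$.
- For (2), both Hamiltonians are at most $-c_0<0$ at $p=0$ when $h$ is small. By convexity, $(1-Ch^\beta)u$ is a subsolution for $H^\delta$, and $(1-Ch^\beta)u^\delta$ is a subsolution for $H$. Maximality gives $|u^\delta-u|\le Cd_\Gamma h^\beta$.

We may thus replace $(H,u)$ by $(H^\delta,u^\delta)$. This changes $E_0$ by at most $Ch$. After increasing $A$, condition (3) becomes
$$\pm\,\mathbf H(X,D\varphi(X))\le Ah\,(\Lambda+[\varphi]_X).\tag{17}$$

Below, $h$ is small and $\langle X\rangle=(1+|X|^2)^{1/2}$. The parameter $\eta>0$ tends to zero with $h$ fixed. We apply Theorem 6 with $\varepsilon=\max(1,A/c)\,h$, where $c$ is the constant in (6). Thus $\varepsilon\ge h$ and $c\varepsilon\ge Ah$.

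### Proof of Theorem 1

Extend $u$ to $t<0$ by $g(x)-Ct$, with $C$ large. The extension is $K$-Lipschitz on $\mathbb R^{1+d}$ for some $K=K(H,\operatorname{Lip}g)$, and it is a subsolution a.e. Take $R=K+3$.

The space-time Hamiltonian $e^{q+H(x,p)}-1$ has the same sign as $q+H(x,p)$. It satisfies (5), because its Hessian in $(q,p)$ is the quadratic form
$$(a,b)\mapsto e^{q+H}\big((a+H_p\cdot b)^2+H_{pp}b\cdot b\big),$$
which is uniformly positive for bounded $(q,p)$. So Theorem 6 and Lemma 7 apply with $m=d+1$ and $\Omega=\{t>0\}$.

*Lower bound.* Since $s\le e^s-1$, the barrier satisfies
$$W_t+H(x,D_xW)+Ah[W]_X\le Ch\Lambda .$$
Let $\varphi=W-C_3h\Lambda t-\eta\langle X\rangle$. Since $U-u$ is bounded, $U-\varphi$ attains its minimum over $G$ at some point $X$. If $X\in G^\circ$, then (17) gives
$$-Ah(\Lambda+[W]_X+\eta)\le Ch\Lambda-Ah[W]_X-C_3h\Lambda+C\eta .$$
This is false for a large constant $C_3$ and small $\eta$. So $X\notin G^\circ$. Since $\varphi\le u$ on $G$, the minimum is at least $-E_0$. Letting $\eta\to0$ gives
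$$U\ge u-E_0-Ch\log(1/h)-C_3h\Lambda t .$$

*Upper bound.* Let $s=C_5h$ and $\xi(t)=C_4h(\Lambda t+\log(1+t/s))$. The constant $C_4$ is chosen below, and $C_5\ge\max(2,4C_4)$ is then taken large. The function
$$U(t,x)-u(t+s,x)-\xi(t)-\eta\langle(t,x)\rangle$$
attains its maximum over $G$ at some $X=(t,x)$.

Suppose that $X\in G^\circ$, and put $r=t+s$. Lemma 7 at $(r,x)$ gives $P=(q,p)\in B_K$ with $q+H(x,p)=0$, such that $U-\varphi$ has a maximum at $X$ for
$$\varphi(Y)=P\cdot(Y-X)+C(\Lambda+1/r)|Y-X|^2+\xi(t_Y)+\eta\langle Y\rangle .$$
Here $t_Y$ is the time coordinate of $Y$.

On $B_h(X)$ we have $t_Y+s\ge r/2$, so $|\xi''|\le4C_4h/r^2\le1/r$. Thus $[\varphi]_X\le C(\Lambda+1/r)$, with $C$ independent of $C_4$ and $C_5$. Also $|D\varphi|\le K+3$ on $B_h(X)$ when $C_5$ is large and $h$ is small. Now (17) gives
$$C_4h(\Lambda+1/r)-C\eta\le CAh(\Lambda+1/r),$$
which is false for large $C_4$ and small $\eta$.

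So $X\notin G^\circ$, and the maximum is at most $E_0+Ks$. Letting $\eta\to0$ gives $U\le u+E_0+2Ks+\xi(t)$. Finally, $\log(1+t/s)\le\log(1/h)+t$ and $h\le h\Lambda=h^\beta$. ∎

### Proof of Theorem 2

There are constants such that $H(x,0)\le-c_0$, $u$ is $K$-Lipschitz, and $c_1d_\Gamma\le u\le Kd_\Gamma$. Put $A_1=A_0/c_1$ and $R=(2+A_1)(K+1)+1$.

Fix $x_0\in G$ and let $r_0=u(x_0)$. Choose a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,0]$, $0\le\zeta''\le1$, and $\zeta'=1$ on $[2,\infty)$. Its only role is to ensure that extrema are attained.

*Lower bound.* Let $\kappa=C_3h\Lambda$, and put
$$\Phi(r)=(1-\kappa)\big(r-\zeta(r-r_0)\big),\qquad \varphi=\Phi(W)-\eta\langle x\rangle .$$
Since $\Phi$ is bounded above and $U\ge0$, the function $U-\varphi$ attains its minimum at some $x\in G$.

Suppose that $d_\Gamma(x)>A_0h$. Put $\mu=\Phi'(W(x))\in[0,1-\kappa]$ and $\omega=\sup_{B_\varepsilon(x)}|D^2W|$. By (6), $\varepsilon\omega\le C$. Hence
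$$[\varphi]_x\le(\mu+Ch)\omega+C\le\mu\omega+C .$$
Convexity and (6) give
$$H(x,\mu DW)\le\mu H(x,DW)-(1-\mu)c_0\le Ch\Lambda-Ah\mu\omega-c_0\kappa .$$
So (17) implies $c_0\kappa\le Ch\Lambda+C\eta$, which is false for large $C_3$ and small $\eta$.

Thus $d_\Gamma(x)\le A_0h$, and the minimum is at least $-u(x)\ge-KA_0h$. Letting $\eta\to0$ and using $W(x_0)\le r_0$, we obtain
$$U(x_0)\ge(1-\kappa)W(x_0)-Ch\ge r_0-\kappa r_0-Ch\log(1/h).$$

*Upper bound.* With $C_4$ and $C_5$ chosen in the same order as before, let
$$\Psi(r)=r+C_4h\big(\Lambda r+\log(1+r/h)\big)+A_1\zeta(r-r_0).$$
Since $U\le A_0h+A_1u$, the function $U-\Psi(u)-\eta\langle\cdot\rangle$ attains its maximum at some $x\in G$. Put $r=u(x)$.

Suppose that $r>C_5h$. For large $C_5$ this implies $x\in G^\circ$. Lemma 7 gives $p\in B_K$ with $H(x,p)=0$ and
$$u(y)\le Q(y):=r+p\cdot(y-x)+C(\Lambda+1/r)|y-x|^2 .$$
Since $\Psi$ is increasing, $U-\varphi$ has a maximum at $x$ for $\varphi=\Psi(Q)+\eta\langle\cdot\rangle$. For large $C_5$ and small $h$, we have on $B_h(x)$
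$$Q\ge r/2,\quad |DQ|\le K+1,\quad 1\le\Psi'(Q)\le2+A_1,\quad |\Psi''(Q)|\le A_1+1/r .$$
Thus $|D\varphi|\le R$ and $[\varphi]_x\le C(\Lambda+1/r)$, with $C$ independent of $C_4$ and $C_5$.

Convexity gives $H(x,\mu p)\ge c_0(\mu-1)$ for $\mu\ge1$. Taking $\mu=\Psi'(r)$, we deduce from (17) that
$$c_0C_4h\Big(\Lambda+\frac1{2r}\Big)-C\eta\le CAh\Big(\Lambda+\frac1r\Big).$$
This is false for large $C_4$ and small $\eta$.

So $r\le C_5h$, and the maximum is at most $U(x)\le Ch$. Letting $\eta\to0$ gives
$$U(x_0)\le\Psi(r_0)+Ch\le r_0+Ch\log(1/h)+Ch\Lambda r_0 .$$
Since $r_0\le Kd_\Gamma(x_0)$ and $h\Lambda=h^\beta$, the theorem follows. ∎

## 6. Sharpness: proof of Theorem 5

In this section $h$ is the grid spacing, which is comparable to the stencil radius.

Fix a function $V$ on $\mathbb R$ that equals $|x|^{1+\alpha}$ for $|x|\le1$, is smooth away from $0$, is at least $1$ for $|x|\ge1$, and is constant for $|x|\ge2$. Let $\delta=h^{2/(3+\alpha)}$, so that $(h/\delta)^2=\delta^{1+\alpha}=h^\beta$. Let $\phi(s)=e^{-s^2}$.

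We use the following observation twice.

**(∗)** Given $k_1,k_2,k_3>0$, there are $a,c>0$ such that, for small $h$ and all $s$,
$$h^\beta\big(k_1c+k_2a\phi''(s)+k_3a^2\phi'(s)^2+o(1)\big)\le V(\delta s),$$
where $o(1)$ is any error tending to zero uniformly in $s$.

Indeed, take $a$ small and then $c$ small. For $|s|\le1/2$ we have $\phi''\le-e^{-1/4}$, so the bracket is negative. For $|s|\ge1/2$ the bracket is less than $1/4$, while $V(\delta s)\ge h^\beta/4$.

### The Lax–Friedrichs scheme

In dimension one, with time step $h$, the scheme is
$$U_j^{n+1}=\frac{U^n_{j+1}+U^n_{j-1}}2-hH\Big(jh,\frac{U^n_{j+1}-U^n_{j-1}}{2h}\Big),\qquad U_j^0=g(jh).$$
It is monotone whenever $|H_p|\le1$.

*The logarithm.* Let $H=\log\cosh p$. As Lax observed [11], the scheme can be linearized: $Z=e^{-U/h}$ satisfies $Z_j^{n+1}=(Z_{j+1}^n+Z_{j-1}^n)/2$.

The Legendre transform of $H$ is
$$\ell(v)=\tfrac12\big((1+v)\log(1+v)+(1-v)\log(1-v)\big),\qquad |v|\le1 .$$
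Take $g=-\chi\ell$, where $\chi\in C_c^\infty(-1,1)$, $0\le\chi\le1$, and $\chi=1$ on $[-\frac12,\frac12]$. The Hopf–Lax formula gives $u(1,0)=0$.

For $h=1/n$, Stirling's formula gives
$$Z_0^n\ge\sum_{n/4\le i\le3n/4}2^{-n}\binom ni e^{n\ell(2i/n-1)}\ge c\sqrt n .$$
Hence
$$(u-U)(1,0)\ge\tfrac12h\log(1/h)-Ch .\tag{18}$$

*The power.* Let $H=\log\cosh p-V(x)$ and $g=0$. Then $u(t,0)=0$, because the Lagrangian $\ell+V$ is nonnegative and vanishes at rest at the origin.

Put $\psi=cth^\beta-ah\phi(x/\delta)$. Insert $\psi$ into the scheme, subtract the right side from the left, and divide by $h$. Taylor expansion gives the residual
$$h^\beta\big(c+\tfrac12a\phi''+\tfrac12a^2\phi'^2+o(1)\big)-V(x),$$
which is nonpositive by (∗). Since $\psi(0,\cdot)\le0$, monotonicity gives $U\ge\psi$. Thus, at all grid times,
$$(U-u)(t,0)\ge c\,t\,h^\beta-ah .\tag{19}$$

### Fast marching

We need the following comparison principle. Let $U\ge0$ solve (4). Suppose that every node where $\psi>0$ lies outside $\Gamma_h$ and satisfies $\sum_i(D_i^h\psi)^2\le f^2$. Then $\psi\le U$.

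To prove this, replace $\psi$ by $(1-\eta)\psi$ with $0<\eta<1$, and suppose that $\psi(x)>U(x)$. Then $D_i^hU(x)\ge D_i^h\psi(x)+c\eta$ for some $i$. So some neighbour $y$ satisfies
$$U(x)-U(y)\ge\max\{0,\psi(x)-\psi(y)\}+c\eta h .$$
Thus $\psi(y)>U(y)$ and $U(y)\le U(x)-c\eta h$. Iterating contradicts $U\ge0$. Letting $\eta\to0$ proves the principle.

*The logarithm.* This loss at a point source is well known (compare [19]); we include a proof. Let $d=2$, $f=1$, $\Gamma=\Gamma_h=\{0\}$, and first take $h=1$. In polar coordinates, put
$$\tau=|\sin\vartheta\cos\vartheta|,\qquad \psi=r+\tfrac12\tau^2\log r+r^{-1/2},\qquad \psi(0)=0 .$$
As $r\to\infty$,
$$|D\psi|^2=1+\tau^2/r-r^{-3/2}+O(r^{-2}\log^2r),$$
$$D_1^h\psi=\Big(|\partial_1\psi|-\frac{\sin^2\vartheta}{2r}+O(r^{-2}\log r)\Big)_+ .$$
The same formula holds for $D_2^h\psi$ with $\partial_2\psi$ and $\cos^2\vartheta$. Therefore
$$\sum_i(D_i^h\psi)^2\le1+\frac{\tau^2-\tau(|\sin\vartheta|+|\cos\vartheta|)}r-r^{-3/2}+O(r^{-2}\log^2r),$$
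which is at most $1$ for large $r$.

The comparison principle now applies to $\psi-C$ and gives $U(n,n)\ge\sqrt2\,n+\frac18\log n-C$. Rescaling to $h=1/n$, we obtain
$$(U-u)(1,1)\ge\tfrac18h\log(1/h)-Ch .\tag{20}$$

*The power.* Let $f^2=1+V(x_1-x_2)$, $\Gamma=\{x_1+x_2\le0\}$ and $\Gamma_h=\Gamma\cap h\mathbb Z^2$. On the positive diagonal, $u=d_\Gamma$. Put
$$\psi=(1+ch^\beta)\frac{x_1+x_2}{\sqrt2}-ah\,\phi\Big(\frac{x_1-x_2}\delta\Big).$$
This function is negative on $\Gamma$, and for small $h$ it is increasing in both variables. Taylor expansion and (∗) give
$$\sum_i(D_i^h\psi)^2=1+h^\beta\big(2c+\sqrt2\,a\phi''+2a^2\phi'^2+o(1)\big)\le f^2 .$$
So $U\ge\psi$. At the nodes of the positive diagonal this says
$$U-u\ge c\,d_\Gamma\,h^\beta-ah .\tag{21}$$
This completes the proof of Theorem 5. ∎
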